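\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\HH{\mathbb{H}}
\def\fg{\mathfrak{g}}
\def\fm{\mathfrak{m}}
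\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\one{\mathbf{1}}
\def\ox{\otimes}
\def\dR{\mathrm{dR}}
\def\mot{\mathrm{mot}}
\def\WD{\mathrm{WD}}
\def\Bun{\mathrm{Bun}}
\def\Hk{\mathrm{Hk}}
\def\Par{\mathrm{Par}}
\def\Sh{\mathrm{Sh}}
\def\cInd{\text{c-Ind}}
\def\aisom{\xrightarrow{\sim}}

\begin{document}
\title{On the locally analytic $\text{Ext}^1$-conjecture\\ in the supercuspidal $\text{GL}_n(L)$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}
Let $L/\Q_p$ be finite and let $\pi$ be a supercuspidal representation of $\GL_n(L)$. For every $1\le j\le n-1$ we define a locally analytic representation $\Pi^j$ from the de Rham complex of a Rapoport-Zink tower over the Grassmannian of $j$-planes. We identify $\Ext^1(\Pi^j,\pi)$, canonically up to a scalar, with the $j$-th exterior power of the de Rham module attached to $\pi$. We then prove local-global compatibility for definite unitary groups in trivial weight: some embedding of $\pi$ in a Hecke eigenspace of completed cohomology extends to a given non-split extension if and only if that extension corresponds to the last step of the Hodge filtration. This gives the isomorphisms of Breuil's $\Ext^1$-conjecture at all simple roots, together with their relation to the Hodge filtration. The admissibility, finite length and injectivity assertions of the conjecture are not proved here.

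\tableofcontents

\section{Introduction}
Let $L$ be a finite extension of $\Q_p$, let $E/\Q_p$ be a large finite coefficient field, and put $G=\GL_n(L)$ with $n\ge2$. A de Rham representation of $\Gal(\bar L/L)$ amounts to a Weil-Deligne representation together with a Hodge filtration. The classical local Langlands correspondence accounts for the first of these. Breuil's $\Ext^1$-conjecture \cite{Bre19} predicts that the second is recorded by extensions of locally analytic representations of $G$, one for each simple root and each embedding $\sigma:L\hookrightarrow E$.

Fix $\sigma$. Let $V$ be an $n$-dimensional de Rham representation over $E$ whose Hodge filtration jumps at $0,1,\dots,n-1$ for every embedding. We attach to it the following objects.
\begin{itemize}
\item $M=D_{\mathrm{pst}}(V)$ is its Deligne-Fontaine module. \emph{We assume throughout that the Weil-Deligne representation $\WD(M)$ is absolutely irreducible.}
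\item $\pi$ is the supercuspidal representation of $G$ with $\mathrm{rec}(\pi\ox|\det|^{(1-n)/2})=\WD(M)$.
\item For $a\in\Z$, $G_a$ is the automorphism group of the semistable bundle $\cE_a$ of rank $n$ and degree $a$ on the Fargues-Fontaine curve of $L$. It is an inner form of $G=G_0$, and $\pi_a$ is the Jacquet-Langlands transfer of $\pi$ to $G_a$, which is again supercuspidal.
\item $D_\sigma=D_{\dR,\sigma}(V)$. As an $E$-vector space it depends only on $M$. For $1\le j\le n-1$, the Hodge filtration gives a line
\[
\ell_j(V):=\wedge^j\Fil^{n-j}D_\sigma\subset\wedge^jD_\sigma .
\]
\end{itemize}
In this case the conjecture asks for admissible locally $\sigma$-analytic representations $\Pi^j$ of finite length and isomorphisms $\wedge^jD_\sigma\cong\Ext^1(\Pi^j,\pi)$, both depending only on $M$. Whenever $V$ comes from an automorphic form on a definite unitary group, the extension given by $\ell_j(V)$ should embed in the corresponding eigenspace of completed cohomology.

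For $n=2$ the isomorphism was obtained by Ding \cite{Din22} when $L=\Q_p$, and by Su \cite{Su25} for all $L$. Su applies wall-crossing to the de Rham complex of the Drinfeld curves studied in \cite{DLB17,CDN20}. Qiu and Su \cite{QS25} realize these representations in the completed cohomology of Shimura curves and deduce their admissibility. For $n\ge3$, the results of \cite{Bre19,BD23,BQ24,Qia26} concern principal series and Steinberg representations. Duality and finiteness theorems for vector bundles on Drinfeld spaces are proved in \cite{LSW26}. Here we treat supercuspidal $\pi$, for all $n$ and all $j$.

The geometric objects we use are the Rapoport-Zink towers $\{\cM_{j,K}\}_{K\subset G_j}$ of minuscule modifications $\cE_0\hookrightarrow\cE_j$, viewed over $E$ through $\sigma$. They are \'etale over the Grassmannian of $j$-planes, which has dimension $d_j=j(n-j)$. The case $j=1$ is the Drinfeld tower. Define
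\begin{align}
\Omega^i_j[M]:=\Hom_{G_j}\big(\pi_j,\varinjlim_KH^0(\cM_{j,K},\Omega^i)\big),\qquad B_j[M]:=d\,\Omega_j^{d_j-1}[M]\subset\Omega_j^{d_j}[M].
\end{align}
These are modules over the locally $\sigma$-analytic distribution algebra $D_\sigma(G,E)$. We will see that $B_j[M]$ is closed, and we let $\Pi^j$ be its strong dual. For $n=2$, the module $B_1[M]$ is the module $\cO_\sigma[M]$ of \cite{Su25}, whose Galois representation is our $V(1)$.

\begin{theorem}\label{thm:A}
Let $1\le j\le n-1$, and let $\pi'$ be the strong dual of $\pi$.
\begin{enumerate}[(i)]
\item (Theorem \ref{thm:ext}) The space $\Ext^1_{D_\sigma(G,E)}(\pi',B_j[M])$ has dimension $\binom nj$.
\item (Theorem \ref{thm:ext}) The universal extension of $\pi'$ by $B_j[M]$ is $\Omega^{d_j}_j[M]$. Moreover $\Pi^j$ has no non-zero smooth vector.
\item (Corollary \ref{cor:R}) There is an isomorphism, canonical up to a scalar and depending only on $M$, $\sigma$ and $j$,
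\[
R_j:\wedge^jD_\sigma\aisom\Ext^1_{D_\sigma(G,E)}(\pi',B_j[M]).
\]
\end{enumerate}
\end{theorem}
The isomorphisms extend to all regular weights (Corollary \ref{cor:weights}).

For a line $\ell\subset\wedge^jD_\sigma$, let $0\to\pi\to\Pi^j(\ell)\to\Pi^j\to0$ be the extension dual to $R_j(\ell)$. Our main result says that $R_j$ is the isomorphism seen by completed cohomology. Let $F/F^+$ be a CM extension in which the places above $p$ split, and let $\tilde v$ be a place of $F$ with $F_{\tilde v}=L$. Let $\widehat S$ be the space of $p$-adic automorphic forms of a definite unitary group for $F/F^+$, of infinite level at the place below $\tilde v$ and of neat level elsewhere (see Section \ref{sec:global}).

\begin{theorem}[Theorem \ref{thm:lgc}]\label{thm:B}
Let $\rho:\Gal(\bar F/F)\to\GL_n(E)$ be such that the Hecke eigenspace $\widehat S[\fm_\rho]$ has a non-zero smooth vector and $D_{\mathrm{pst}}(\rho_{\tilde v})\cong M$. For $1\le j\le n-1$ and a line $\ell\subset\wedge^jD_\sigma$, the restriction map
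\[
\Hom_G(\Pi^j(\ell),\widehat S[\fm_\rho])\longrightarrow\Hom_G(\pi,\widehat S[\fm_\rho])
\]
is non-zero if and only if $\ell=\ell_j(\rho_{\tilde v})$. For this line it is surjective, provided that the automorphic representations attached to $\rho$ occur with multiplicity one.
\end{theorem}
There is no hypothesis on $p$, on $L$, on the residual representation or on the position of the Hodge filtration.

\begin{remark}
These theorems fall short of the full supercuspidal case of the conjecture in two respects. First, we do not prove that $\Pi^j$ is admissible of finite length, nor that the maps $\Pi^j(\ell)\to\widehat S[\fm_\rho]$ are injective (see Remark \ref{rem:image}). Second, Theorem \ref{thm:B} is proved only for the weights $0,\dots,n-1$.
\end{remark}

The main difficulty is the following. For $1<j<n-1$ the representation $\wedge^j\WD(M)$ is in general reducible. So equivariance for the Weil group does not determine $R_j$, and knowing the Galois representation in the cohomology of a Shimura variety does not locate the Hodge line in the $\Ext^1$-group. We get around this in three steps.
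\begin{enumerate}[(i)]
\item We apply the de Rham realization to Scholze's motivic spectral action \cite{Sch25}. This expresses the cohomology of the $j$-th tower as the $j$-th exterior power of that of the Drinfeld tower, compatibly with geometric Satake.
\item We show that the contraction $\wedge^jD_\sigma\ox D_\sigma^*\to\wedge^{j-1}D_\sigma$ factors through restriction to the incidence locus in the product of the two towers. This locus has dimension $d_j+j-1$, so classes in $\Fil^{d_j+j}$ vanish on it. That forces the classes of invariant holomorphic forms into the Pl\"ucker line.
\item We produce enough such forms on a compact Shimura variety, using its Igusa stack and Hirzebruch proportionality.
\end{enumerate}
The use of the spectral action at an irreducible parameter follows \cite[\S X.2]{FS21} and \cite{AL21}. The possibility of a $p$-adic realization is pointed out in \cite[Remark 2.1]{Sch25} and in the introduction of \cite{DHKZ26}. The passage from invariant forms to completed cohomology is that of \cite{DLB17}. We also need our towers to be Stein, which Hansen \cite{Han21} conjectured for all local Shimura varieties, and we include a proof of the case we use.

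\subsubsection*{Notations and conventions}
Let $\varpi$ be a uniformizer of $L$, $\mathbb F_q$ its residue field, $W_L$ its Weil group and $L_n$ its unramified extension of degree $n$. Let $C$ be the completion of $\bar L$, with residue field $k$. Class field theory sends uniformizers to geometric Frobenius elements. We fix once and for all an embedding $E\subset C$ whose composite with $\sigma$ is the inclusion of $L$. We assume that $E$ contains $L_n$, $\sqrt p$ and all conjugates of $L$, and that the $\pi_a$ are defined over $E$. We also write $\pi_a$ for its base change to $C$. Strong duals, linear duals and smooth contragredients are denoted by $(-)'$, $(-)^*$ and $(-)^\vee$. Put $\fg=\mathfrak{gl}_n(L)\ox_{L,\sigma}E$. Maps between topological representations are continuous. Compact open subgroups $K\subset G_a$ are always taken sufficiently small.

\section{Hecke operators and Rapoport-Zink towers}
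This section is local. We compute the supercuspidal part of the de Rham cohomology of the towers, deduce the extension groups, and then compare the $j$-th tower with the first one.

\subsection{Rapoport-Zink towers over Grassmannians}
Let $\Bun$ be the stack of rank $n$ bundles on the Fargues-Fontaine curve of $L$ \cite{FS21}, base changed to $\mathrm{Spd}\,C$. All stacks below are over $\mathrm{Spd}\,C$, so the curve has a distinguished point $\infty$. The bundle $\cE_a$ defines an open immersion $i_a:[*/G_a]\to\Bun$. For $0\le j\le n-1$, let $\Hk^j$ classify inclusions $\cE\subset\cE'$ whose cokernel is locally free of rank $j$ on $\infty$. The maps $s,t:\Hk^j\to\Bun$ sending an inclusion to $\cE$ and to $\cE'$ are Grassmannian bundles of relative dimension $d_j$.

Let $j\ge1$, and let $\cM_{a,j,\infty}$ be the space of maps $f:\cE_a\to\cE_{a+j}$ which define a point of $\Hk^j$. It carries an action of $G_a\times G_{a+j}$. The bundles and their automorphisms are defined over $\mathbb F_{q^n}$, so this space and its action are defined over $L_n$. The quotient by a compact open subgroup $K$ of either factor is a Rapoport-Zink space of EL type, possibly after dualizing the bundles \cite[\S24.3]{SW20}. It is a smooth partially proper rigid space, \'etale over a Grassmannian. We put $\cM_{j,K}=\cM_{0,j,\infty}/K$ for $K\subset G_j$.

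The formal model in the next proof is built from approximate sections, as in \cite[\S II.1]{Sch15}.

\begin{proposition}\label{prop:stein}
For $K$ small in $G_a$ or in $G_{a+j}$, the space $\cM_{a,j,\infty}/K$ is Stein.
\end{proposition}
\begin{proof}
\emph{Step 1: infinite level.} The bundle $\cE_a^\vee\ox\cE_{a+j}$ is semistable of slope $j/n\in(0,1)$. Its space of sections is therefore the universal cover of a formal group over $\mathbb F_{q^n}$, and over $C$ it is a perfectoid open polydisc \cite[Proposition II.2.5]{FS21}. Let $x_1,\dots,x_u$ be the coordinates and $\|x\|=\max|x_l|$. A small $K$ acts by automorphisms of the formal group, so it preserves $\|x\|$.

The locus where $f$ has rank at most $n-j$ at $\infty$ is Zariski closed. On it, $\det f$ vanishes to order at least $j$ at $\infty$. So $\det f$ is a section of a line bundle of degree $0$, that is, a continuous function with values in $L$. The space $\cM_{a,j,\infty}$ is the part of this locus where $\det f\ne0$.

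Hence $\cM_{a,j,\infty}/K$ is a disjoint union of pieces $X$ on which $|\det f|$ is constant. Fix one, with preimage $X_\infty$. For $r<1$ in $|C^\times|$, the subset $X_\infty(r)=\{\|x\|\le r\}$ is affinoid perfectoid. Let $X(r)\subset X$ be its image. It suffices to prove the following claim.
\begin{quote}
For $r<r'<r''<1$ there are finitely many $h_i\in\cO(X(r''))$ such that $W=\{|h_i|\le1\text{ for all }i\}$ is affinoid and $X(r)\subset W\subset X(r')$.
\end{quote}
Indeed, apply this to consecutive triples in a sequence of radii increasing to $1$. We get an exhaustion by affinoids, each a Weierstrass domain in the next and relatively compact in the one after.

\emph{Step 2: a formal model.} Call an affinoid perfectoid open $U\subset X_\infty$ \emph{good} if it is the preimage of an affinoid $U_{K'}$ at some finite level and $\varinjlim_{K'}\cO(U_{K'})$ is dense in $\cO(U)$. Good opens cover $X_\infty$ by \cite[Theorem 6.5.4]{SW13}, and rational subsets of good opens are good.

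Write $X_\infty(r'')=\mathrm{Spa}(A,A^+)$. Choose $f_0,\dots,f_m\in A$ generating the unit ideal, such that the standard rational cover they define refines a cover by good opens. Let $y_0$ be a constant of absolute value $r$, and let $y_l=x_l$ for $l\ge1$. The sets
\[
U^{il}=\{|f_i|=\|f\|,\ |y_l|=\|y\|\}
\]
are good. Take $K'\subset K$ normal and so small that the $U^{il}$ descend to affinoids $U^{il}_{K'}$, on which the $f$'s and the $y$'s can be approximated with errors at most $|p|\|f\|$ and $|p|\|y\|$ respectively.

The intersections of these affinoids are cut out by conditions $|g|=1$ with $g$ power-bounded. So the formal schemes $\mathrm{Spf}\,\cO^\circ(U^{il}_{K'})$ glue to an admissible formal model $\mathfrak X$ of $X_\infty(r'')/K'$. The functions bounded by $\|f\|$, respectively by $\|y\|$, form line bundles $\cL_1$, $\cL_2$ on $\mathfrak X$. Modulo $p$, the $f_i$ and the $y_l$ are well-defined generating sections of them. They give an affine morphism $\mathfrak X_k\to\mathbb P^m\times\mathbb P^u$.

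Now $\cO^+(U^{il})$ is the completed integral closure of $A^+[f/f_i,y/y_l]$. Hence there are $g_1,\dots,g_w\in A^+$ such that a finite set of topological generators of each $\cO^\circ(U^{il}_{K'})$ is, modulo $p$, integral over $\cO_C[g,f/f_i,y/y_l]$. Shrink $K'$ so that the $g$'s are also defined modulo $p$ on $\mathfrak X$. This replaces each $\cO^\circ(U^{il}_{K'})$ by an integral extension. Its reduction injects into that of $\cO^+(U^{il})$, because pullback preserves supremum norms. We thus obtain a \emph{finite} morphism
\[
\mathfrak X_k\to\mathbb P^m\times\mathbb P^u\times\mathbb A^w .
\]

\emph{Step 3: the functions.} By Serre vanishing there is $b\ge1$ with $H^1(\mathfrak X_k,\cL_1^b\ox\cL_2^e)=0$ for all $e\ge b$. By finite presentation, our data modulo some $p^\varepsilon$ are base changed from $k$. So sections of these bundles lift from $\mathfrak X_k$ to $\mathfrak X$ by successive approximation. Lifting $f_i^by_l^e$ gives functions $h_{il}$ on $X_\infty(r'')/K'$ with
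\begin{align}\label{eq:approx}
|h_{il}-f_i^by_l^e|<\|f\|^b\|y\|^e,\qquad\text{hence}\qquad\max|h_{il}|=\|f\|^b\max(r,\|x\|)^e.
\end{align}
The function $\|f\|$ is bounded above and away from $0$. For large $e$ we can therefore rescale the $h_{il}$ so that their maximum is at most $1$ over $X(r)$ and greater than $1$ outside $X(r')$. We may approximate them by functions defined over a finite extension of $L_n$. Take for the $h_i$ the coefficients of their characteristic polynomials over the $L_n$-model of $X(r'')$. Then $X(r)\subset W\subset X(r')$.

The space $W$ is compact and lies in the partially proper open set $\{\|x\|<r''\}$. So the map $(h_i)$ from $W$ to the closed unit polydisc is proper. A fibre of positive dimension would give a connected reduced proper subspace of positive dimension in $X_\infty(r'')/K'$. The $h_{il}$ would be constant on it, so by \eqref{eq:approx} it would lie in a single affinoid $U^{il}_{K'}$, which is impossible. Thus the map is finite and $W$ is affinoid.
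\end{proof}

In particular the $\Omega^i_j[M]$ are nuclear Fr\'echet spaces. The action of $G$ on $\cM_{j,K}$ is continuous and lifts its action on the Grassmannian. As in \cite[\S2.2]{Su25}, it follows that they are $D_\sigma(G,E)$-modules, dual to locally $\sigma$-analytic representations.

\subsection{Sheaves with de Rham coefficients}
We use the following results on motives, with coefficients in $\Q(\sqrt p)$.
\begin{enumerate}[(a)]
\item Berkovich motives form a six-functor formalism $Y\mapsto D_\mot(Y)$ on small v-stacks. Smooth partially proper rigid spaces and Grassmannian bundles are cohomologically smooth \cite{Sch24}, \cite[\S2]{Sch25}. The category $D_\mot(C)$ agrees with Ayoub's category of rigid analytic motives over $C$: after tilting, both are identified with motives over $k$ with monodromy \cite{BGV23,Sch24}.
\item Overconvergent de Rham homology is a symmetric monoidal colimit-preserving functor from rigid analytic motives over $C$ to the derived category $D(C)$ of $C$-vector spaces \cite{Vez18,LBV23}.
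\item The category $D_\mot(\Bun)$ is obtained by base change along $D_\mot(k)\to D_\mot(C)$ from its analogue over $k$. The latter is glued along the Harder-Narasimhan strata from the categories $D(J_b)\ox D_\mot(k)$. Here $J_b$ is the automorphism group of the isocrystal $b$, and $D(J_b)$ is its derived category of smooth representations \cite[\S3]{Sch25}.
\item Geometric Satake sends representations of $\GL_n$ to kernels on the Hecke stack, and tensor products to convolutions. The resulting Hecke action extends to a $D_\mot(k)$-linear action of the perfect complexes on the stack of $L$-parameters. Its $\ell$-adic realization gives the excursion operators of \cite{FS21}. See \cite[Theorem 6.2, Corollary 6.3]{Sch25}.
\end{enumerate}
Using (b), put $\cD(Y)=D_\mot(Y)\ox_{D_\mot(C)}D(C)$. These categories inherit $\ox$, $f^*$ and $f_!$, with base change and the projection formula. Tate twists become trivial. For a smooth partially proper rigid space $X$ over $C$ we have
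\begin{align}\label{eq:dR}
\Hom_{\cD(X)}(\one,\one[i])=H^i_\dR(X),
\end{align}
compatibly with pullbacks and cup products. Indeed, the left adjoint of pullback to $X$ sends $\one$ to the de Rham homology of $X$.

By (c), $\cD(\Bun)$ is glued from the derived categories of smooth $C$-linear representations of the $J_b$. By (d), it is acted on by the perfect complexes on the stack $\Par$ of $n$-dimensional Weil-Deligne representations over $C$. Put
\[
T_{-j}=s_!t^*[d_j],\qquad T_j=t_!s^*[d_j],\qquad A_a=i_{a!}\pi_a .
\]
Let $\cV$ be the tautological bundle on $\Par$ or its dual, whichever acts by $T_{-1}$. Then $\wedge^j\cV$ acts by $T_{-j}$, and its dual acts by $T_j$.

For a map $b:\cT\to\Bun$ and $B\in\cD(\Bun)$, define
\begin{align}\label{eq:H}
\HH^i_j(\cT,B):=\Hom_{\cD(\cT\times_{\Bun,s}\Hk^j)}(t^*B,\one[i])=\Hom_{\cD(\cT)}(b^*T_{-j}B,\one[i-d_j]).
\end{align}
The equality holds because $s_![2d_j]$ is left adjoint to $s^*$. For $K\subset G_a$, put
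\[
P_K=i_{a!}\,\cInd_K^{G_a}\one,\qquad\cT_K=\cT\times_{\Bun,s}\Hk^j\times_{t,\Bun}[*/K].
\]
Suppose that $\cT_K$ is a smooth partially proper rigid space. As $[*/K]\to\Bun$ is \'etale, \eqref{eq:dR} gives $\HH^i_j(\cT,P_K)=H^i_\dR(\cT_K)$.

For a module $U$ over the Hecke algebra of $(G_a,K)$, write $U[\pi_a]=\Hom(\pi_a^K,U)$. Let $\zeta=\varpi-\omega_\pi(\varpi)$, where $\varpi$ is viewed in the centre of $G_a$ and $\omega_\pi$ is the central character. The supercuspidal representation $\pi_a$ is projective among smooth representations killed by $\zeta$. So on modules killed by $\zeta$ the functor $[\pi_a]$ is given by an idempotent, which cuts out $A_a$ from $P_K/\zeta$. From the triangle $P_K\xrightarrow{\zeta}P_K\to P_K/\zeta$ we obtain an exact sequence, functorial in $\cT$,
\begin{align}\label{eq:zeta}
0\to\big(H^{i-1}_\dR(\cT_K)/\zeta\big)[\pi_a]\to\HH^i_j(\cT,A_a)\to H^i_\dR(\cT_K)[\pi_a]\to0.
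\end{align}
If $\cT$ is the point $\cE_{a-j}$, then $\cT_K=\cM_{a-j,j,\infty}/K$. Here $\varpi^{\Z}$ permutes freely the pieces on which $|\det f|$ is constant. So $\zeta$ is surjective on differential forms and on cohomology. In this case the first term of \eqref{eq:zeta} vanishes, and $[\pi_a]$ commutes with taking the cohomology of the de Rham complex.

\subsection{The supercuspidal part of de Rham cohomology}
Let $\cD_\pi\subset\cD(\Bun)$ be the product over $a\in\Z$ of the images under $i_{a!}$ of the derived categories of the Bernstein blocks of the $\pi_a$.

\begin{proposition}\label{prop:block}
The category $\cD_\pi$ is a direct factor of $\cD(\Bun)$, stable under Hecke operators. There are an $n$-dimensional $C$-vector space $D$ and a $t$-exact autoequivalence $\Theta$ of $\cD_\pi$, with $\Theta A_a\cong A_{a-1}$, such that on $\cD_\pi$
\[
T_{-j}=\wedge^jD^*\ox\Theta^j,\qquad T_j=\wedge^jD\ox\Theta^{-j}.
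\]
A $\GL_n$-map between tensor products of exterior powers acts by the corresponding map of tensor spaces on $D$.
\end{proposition}
\begin{proof}
Before realization, a function on the stack of parameters acts $D_\mot(k)$-linearly on $D(J_b)\ox D_\mot(k)$. The unit of $D_\mot(k)$ has only scalar endomorphisms, so this action is through the Bernstein centre of $J_b$. It is therefore the same in the de Rham and $\ell$-adic realizations. This is the argument for independence of $\ell$ in \cite{Sch25}.

On a stratum which is not semistable, all parameters are reducible \cite[Theorem IX.7.2]{FS21}. On the semistable strata they are the usual semisimplified parameters \cite[Theorem 1.0.3]{HKW22}. Let $\Par_\pi$ be the connected component of $\Par$ containing the parameter of $\pi$. It consists of the unramified twists of this parameter. We conclude that its idempotent cuts out exactly $\cD_\pi$.

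We have $\Par_\pi\cong\mathbb G_m\times B\mathbb G_m$. Vector bundles on $\mathbb G_m$ are trivial, so $\cV|_{\Par_\pi}\cong D^*\ox\cL$ for a vector space $D$ and a line bundle $\cL$. Let $\Theta$ be the action of $\cL$. The formulas and the last assertion follow because the action is monoidal.

It remains to prove exactness. Each block is equivalent to the category of modules over the principal ideal domain $C[X^{\pm1}]$. An autoequivalence of the derived category of this ring sends the ring to an indecomposable compact generator, hence to a shift of itself. So $\Theta$, from the block in degree $a$ to the block in degree $a-1$, is exact up to a shift. It preserves parameters, whence $\Theta A_a\cong A_{a-1}[m]$ for some $m$.

By \eqref{eq:H} and \eqref{eq:zeta}, the space $\cM_{a-1,1,\infty}/K$ with $K\subset G_a$ then has non-zero de Rham cohomology in degree $d_1+m$. It is Stein of dimension $d_1$, so $m\le0$. Exchanging $s$ and $t$, the same argument for $T_1A_{a-1}$ and $K\subset G_{a-1}$ gives $-m\le0$.
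\end{proof}

We fix isomorphisms $\Theta A_a\cong A_{a-1}$ from now on.

\begin{theorem}\label{thm:coh}
There are finite-dimensional $E$-vector spaces $N_j$ and strict exact sequences of $D_\sigma(G,E)$-modules
\[
0\to\Omega^0_j[M]\to\cdots\to\Omega_j^{d_j}[M]\to N_j\ox_E\pi'\to0 .
\]
We have $N_j\ox_EC=\wedge^jD$. After rescaling, the resulting isomorphism $N_j\ox C\cong\wedge^jN_1\ox C$ descends to an isomorphism $N_j\cong\wedge^jN_1$, which is canonical up to $E^\times$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:stein}, the complex $\Omega^\bullet_j[M]$ computes $H^\bullet_\dR(\cM_{j,K})[\pi_j]$. The de Rham complex of a smooth Stein space is strict, and its cohomology is the inverse limit of the finite-dimensional overconvergent cohomology groups of an affinoid exhaustion \cite{GK04}. So the cohomology is the full linear dual of the de Rham homology, whose formation commutes with extension of scalars from $E$ to $C$.

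Over $C$ we have $T_{-j}A_j=\wedge^jD^*\ox A_0$. Apply \eqref{eq:H} and \eqref{eq:zeta} to the point $\cE_0$. We find that the part of the homology dual to $H^\bullet_\dR[\pi_j]$ is $\wedge^jD^*\ox\pi$, placed in degree $d_j$. Since $\pi$ is absolutely irreducible, this part is already $\pi$-isotypic over $E$. This gives the exact sequence.

Changing the isomorphisms $\Theta A_a\cong A_{a-1}$ rescales the identifications $N_j\ox C=\wedge^jD$. Changing the trivialization $\cV\cong D^*\ox\cL$ alters them by $\wedge^jg$, for a single $g\in\GL(D)$, namely the value of the transition matrix at the parameter of $\pi$. So the line spanned by our isomorphism in $\Hom_E(N_j,\wedge^jN_1)\ox C$ is independent of all choices. Every element of $\Gal(\bar L/E)$ transports the construction to itself, and hence preserves this line. By the Ax-Sen-Tate theorem the line is defined over $E$.
\end{proof}

\subsection{Calculations of $\Ext^1_{D_\sigma(G,E)}(\pi',B_j[M])$}
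In this subsection we write $d=d_j$.

\begin{lemma}\label{lem:lie}
We have $H^i(\fg,\Omega^d_j[M])=0$ for $i\le d$, and $\fg\cdot\Omega_j^{d-1}[M]=\Omega_j^{d-1}[M]$.
\end{lemma}
\begin{proof}
On $\cM_{j,K}$ the action gives a surjection from $\cO\ox\fg$ to the tangent bundle. Its kernel $\fp$ is a bundle of parabolic subalgebras, with abelian nilradical $\fn\cong\Omega^1$. Filter the Chevalley-Eilenberg complex $\wedge^\bullet\fg^*\ox\Omega^d$ by the powers of the ideal generated by $\Omega^1\subset\cO\ox\fg^*$. The graded pieces are the $\cO$-linear complexes $\Omega^a\ox(\wedge^\bullet\fp^*\ox\wedge^d\fn)$. On bundles pulled back from the Grassmannian, the functor $H^0(\cM_{j,K},-)[\pi_j]$ is exact. We get a spectral sequence
\[
E_1^{a,b}=H^0\big(\cM_{j,K},\Omega^a\ox\mathcal H^b(\fp,\wedge^d\fn)\big)[\pi_j]\Longrightarrow H^{a+b}(\fg,\Omega_j^d[M]).
\]
In a fibre of $\fp$, take a central element of a Levi subalgebra which acts by $1$ on $\fn$. It acts by zero on cohomology, and with eigenvalues at least $d-b$ on $\wedge^b\fp^*\ox\wedge^d\fn$. So $\mathcal H^b=0$ for $b<d$, and $\mathcal H^d=\wedge^d\fn^*\ox\wedge^d\fn$ is the trivial equivariant line bundle. The row $b=d$ is thus $\Omega_j^\bullet[M]$, whose $H^0$ vanishes. This proves the first assertion.

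By Proposition \ref{prop:stein} there is a $\varpi$-invariant global section $\xi=\sum f_i\ox X_i$ of $\fp$ acting by $1$ on $\fn$. It acts by $a$ on $\Omega^a$, so for an $a$-form $\eta$,
\[
\textstyle\sum_iX_i(f_i\eta)=\big(a+\sum_iX_i(f_i)\big)\eta .
\]
For $a=d$ the left side is zero by Cartan's formula, since $\xi$ defines the zero vector field. Hence $\sum X_i(f_i)=-d$. For $a=d-1$ we get $\eta=-\sum X_i(f_i\eta)$. Apply this to forms killed by $\zeta$, and then apply the idempotent of $\pi_j$.
\end{proof}

\begin{theorem}\label{thm:ext}
The connecting map of $0\to B_j[M]\to\Omega_j^d[M]\to N_j\ox\pi'\to0$ is an isomorphism
\[
\wedge^jN_1\cong N_j\aisom\Ext^1_{D_\sigma(G,E)}(\pi',B_j[M]).
\]
In particular this group has dimension $\binom nj$, and $\Omega^d_j[M]$ is the universal extension. The same holds over the locally $\Q_p$-analytic distribution algebra $D(G,E)$. The representation $\Pi^j$ has no non-zero smooth vector.
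\end{theorem}
\begin{proof}
Let $W$ be a module over either distribution algebra. Then $W^{\fg}$ is a submodule. Indeed, if $X\in\fg$ and $\mathrm{Ad}(g^{-1})X=\sum c_i(g)X_i$, then $X*\mu=\sum(c_i\mu)*X_i$ for every distribution $\mu$.

If $W$ is an extension of $\pi'$ by $\Omega_j^d[M]$, Lemma \ref{lem:lie} shows that $W^{\fg}\to\pi'$ is bijective. So the extension splits, and $\Ext^1(\pi',\Omega_j^d[M])=0$. The same lemma gives $\Hom(\pi',\Omega_j^d[M])=0$. Since $\End(\pi')=E$, the long exact sequence gives the isomorphism.

Finally $B_j[M]$ is a quotient of $\Omega_j^{d-1}[M]$, so $\fg\cdot B_j[M]=B_j[M]$. Dually, $(\Pi^j)^{\fg}=0$.
\end{proof}

\begin{corollary}\label{cor:weights}
Let $V_\lambda$ be an irreducible $\Q_p$-algebraic representation of $G$ over $E$. Let $T^\lambda$ be the translation functor from the trivial infinitesimal character to that of $V_\lambda^*$. Then
\[
\Ext^1_{D(G,E)}\big((V_\lambda\ox\pi)',T^\lambda B_j[M]\big)\cong\wedge^jN_1,
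\]
and the universal extension is $T^\lambda\Omega^d_j[M]$.
\end{corollary}
\begin{proof}
The canonical bundle of the Grassmannian has trivial infinitesimal character, hence so does $\Omega_j^d[M]$. Translation between two regular dominant integral weights is an equivalence between the categories of $D(G,E)$-modules with these generalized infinitesimal characters \cite{JLS22}. It sends $\pi'$ to $V_\lambda^*\ox\pi'$.
\end{proof}

\subsection{An incidence relation}\label{sec:inc}
Let $\cY$ be the stack of diagrams $\cE'\supset\cE\subset\cE''$ with $(\cE\subset\cE')\in\Hk^j$ and $(\cE\subset\cE'')\in\Hk^1$. Let $t',t'':\cY\to\Bun$ record $\cE'$ and $\cE''$. Let $z:\cZ\to\cY$ be the closed substack where $\cE''\subset\cE'$. Put $\delta=d_j+d_1$.

For $B,B'\in\cD(\Bun)$, put $\cF=t'^*B\ox t''^*B'$. The maps recording $\cE$ and $\cE''$ are smooth and proper of relative dimension $\delta$. Pushing forward along them gives
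\begin{align}\label{eq:two}
\Hom(T_{-j}B\ox T_{-1}B',\one)=\Hom_{\cD(\cY)}(\cF,\one[\delta])=\Hom(T_1T_{-j}B\ox B',\one).
\end{align}
The map $\wedge^{j-1}\cV\to\cV^*\ox\wedge^j\cV$ adjoint to the wedge product induces a transformation $c:T_{-(j-1)}\to T_1T_{-j}$. For $\kappa$ in \eqref{eq:two}, we obtain $c^*\kappa\in\Hom(T_{-(j-1)}B\ox B',\one)$.

\begin{lemma}\label{lem:support}
If $z^*\kappa=0$, then $c^*\kappa=0$.
\end{lemma}
\begin{proof}
Let $m$ be the proper map from $\cY$ to the Hecke stack which forgets $\cE$. Let $\iota$ be the closed immersion of $\Hk^{j-1}$ into the Hecke stack. Then $m^{-1}(\Hk^{j-1})=\cZ$.

By (d), $c$ is induced by a map of kernels $\iota_*\one[d_{j-1}]\to m_*\one[\delta]$. By adjunction and proper base change, this map factors through $m_*(g)$ for some $g:z_*\one[d_{j-1}]\to\one[\delta]$. So it suffices to show that $\kappa\circ(g\ox\mathrm{id}_{\cF})=0$, where we omit shifts. Up to sign this composite is $g\circ(\mathrm{id}_{z_*\one}\ox\kappa)$. By the projection formula, $\mathrm{id}_{z_*\one}\ox\kappa=z_*z^*\kappa=0$.
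\end{proof}

Let $\check A_a$ and $\check D$ be the objects attached to $\pi^\vee$ in place of $\pi$. We have $\Hom(A_a\ox\check A_a,\one)=C$. Pushing forward from $\Hk^1$ in the two directions identifies
\begin{align}\label{eq:dual}
\check D=\Hom(A_0\ox T_{-1}\check A_1,\one)=\Hom(T_1A_0\ox\check A_1,\one)=D^*.
\end{align}
So for $B=A_j$ and $B'=\check A_1$, the space \eqref{eq:two} is $\wedge^jD\ox D^*$. Choose surjections $P_K\to A_j$ and $P_{K'}\to\check A_1$, with $K\subset G_j$ and $K'\subset G_1$.

\begin{proposition}\label{prop:inc}
Let $\kappa\in\wedge^jD\ox D^*$, and let $\kappa_P$ be its image in the space \eqref{eq:two} for $B=P_K$ and $B'=P_{K'}$. If $z^*\kappa_P=0$, then the contraction of $\kappa$ in $\wedge^{j-1}D$ is zero.
\end{proposition}
\begin{proof}
The identification of the outer terms of \eqref{eq:two} is the case $X=T_{-j}B$ of the isomorphism $\Hom(X\ox T_{-1}B',\one)=\Hom(T_1X\ox B',\one)$, which is natural in $X$. So both outer terms give the same description $\wedge^jD\ox D^*$, up to sign. By the last assertion of Proposition \ref{prop:block}, $c^*\kappa\in\wedge^{j-1}D$ is then the contraction of $\kappa$, up to sign.

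By Lemma \ref{lem:support}, $c^*\kappa$ becomes zero on $T_{-(j-1)}P_K\ox P_{K'}$. The component of $P_K$ in $\cD_\pi$ is a direct summand which surjects onto $A_j$, and $T_{-(j-1)}$ is $t$-exact on $\cD_\pi$. So $c^*\kappa$ is a linear form which vanishes after composition with a surjection of smooth $G_1$-representations. Hence it is zero.
\end{proof}

\section{Applications to the $p$-adic local Langlands program for $\GL_n(L)$}

\subsection{Arithmetic quotients and Shimura varieties}\label{sec:global}
Let $F/F^+$ be a CM extension in which all places above $p$ split. Let $\tilde v\mid v$ be places of $F$ and $F^+$ with $F_{\tilde v}=L$. Let $\bG/F^+$ be the unitary group of a totally definite hermitian space of dimension $n$, and identify $\bG(F_v^+)=G$ through $\tilde v$. Fix a neat compact open subgroup $U^v\subset\bG(\mathbb A_f^v)$, and put
\[
\cX=\bG(F^+)\backslash\bG(\mathbb A_f)/U^v,\qquad\widehat S=C^0(\cX,E),\qquad Y_{j,K}=\bG(F^+)\backslash\big(\cM_{j,K}\times\bG(\mathbb A_f^v)/U^v\big).
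\]
Thus $\cX=\coprod\Gamma\backslash G$ and $Y_{j,K}=\coprod\Gamma\backslash\cM_{j,K}$, for finitely many torsion-free cocompact lattices $\Gamma\subset G$. Cohomology is taken over $C$ unless we say otherwise.

Put $S=\Hom_G(\pi,C^\infty(\cX,C))$ and $\check S=\Hom_G(\pi^\vee,C^\infty(\cX,C))$. The representation $C^\infty(\cX,C)$ is admissible and semisimple, and integration over $\cX$ makes it self-dual. So $S$ and $\check S$ are finite-dimensional and in perfect duality.

Let $\mathbb T$ be the algebra of spherical Hecke operators at the split places, away from $p$, at which $U^v$ is hyperspecial. Then $S=\bigoplus S[\fm]$ is a sum of eigenspaces. Each $\fm$ has an $n$-dimensional Galois representation $\rho_\fm$, normalized by $\mathrm{rec}(-\ox|\det|^{(1-n)/2})$ at split places. Its restriction $\rho_{\fm,\tilde v}$ is de Rham, with jumps $0,\dots,n-1$ and Weil-Deligne representation $\WD(M)$ \cite{Car14}. Conversely, the same compatibility shows that any $\rho$ as in Theorem \ref{thm:B} is one of the $\rho_\fm$.

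The next proposition collects known results in the form we need.

\begin{proposition}\label{prop:sh}
There is an inner form $\bH_j$ of $\bG$ which is $G_j$ at $v$, has signature $(j,n-j)$ at one real place, and is isomorphic to $\bG$ at all other places. There is an integer $c_j\ge1$ such that the union $\Sh_{j,K}$ of $c_j$ copies of its Shimura variety of level $KU^v$ has the following properties.
\begin{enumerate}[(i)]
\item It is smooth and projective over $L$ if $F^+\ne\Q$ or $j=1$. Its basic locus is a union of $c_j$ copies of $Y_{j,K}$, compatibly with Hecke operators and Weil descent data. For $j=1$ the basic locus is everything.
\item There is a v-stack $\cI\to\Bun$ with $\cI_K=\Sh_{j,K}$ over $C$, compatibly with the action of $G_j$. The basic locus is the preimage of the stratum of $\cE_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The obstruction to the existence of an inner form with given localizations lies in $\Z/(n,2)$. The two places where we change $\bG$ each contribute $j$, so it vanishes. Let the Shimura datum $h$ be $\mathrm{diag}((z/\bar z)^{\pm1}1_j,1_{n-j})$ at the indefinite place and trivial at the others. We embed its reflex field $F$ in $L$, and choose the sign, so that the local datum at $v$ is that of $\cM_{j,K}$. If $F^+\ne\Q$ or $j=1$, the group is anisotropic and the variety is projective.

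We pass to a PEL datum as in \cite{RSZ21}. Let $\bH_j'$ be the group of similitudes with rational multiplier, and let $\mathbf Z$ be its centre. Since the $p$-adic places split, there is a CM type $\Phi\subset\Hom(F,C)$ which is stable under $\Gal(\bar L/\Q_p)$ and such that $(\bH_j',h_\Phi h)$ is of PEL type. Multiplication gives a map
\begin{align}\label{eq:mult}
\Sh(\mathbf Z,h_\Phi)\times\Sh(\bH_j,h)\to\Sh(\bH_j',h_\Phi h).
\end{align}
It is defined over the compositum $F'$ of $F$ and the reflex field of $\Phi$. By the choice of $\Phi$, the completion of $F'$ in $C$ is still $L$. By the Hasse principle for $\bH_j$, the map \eqref{eq:mult} identifies each slice $\{*\}\times\Sh(\bH_j,h)$ with a fibre of the multiplier map, at infinite level.

The PEL moduli space is a union of $c_j=|\ker^1(\Q,\bH_j')|$ copies of $\Sh(\bH'_j,h_\Phi h)$. By \cite[Theorems 6.30 and 6.36]{RZ96}, its basic locus is a union of $c_j$ arithmetic quotients of a Rapoport-Zink space. The uniformizing group is the similitude group of $\bG$, by the Hasse principle for adjoint groups. The datum at $p$ is of linear type. The Rapoport-Zink space is the product of $\cM_{j,K}$, of discrete sets at the other places above $p$, and of a zero-dimensional factor for the multiplier. The descent datum on this last factor is the one coming from $\Sh(\mathbf Z,h_\Phi)$. Passing to a fibre of the multiplier map, and using the Hasse principle for $\bG$, gives (i). For $j=1$ there is no other Newton stratum, since every subsheaf of $\cE_1$ of rank $n$ and degree $0$ is semistable.

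For (ii), let $H=(\mathrm{Res}_{F^+/\Q}\bH_j)_{\Q_p}$. By \cite[Theorem I]{DHKZ26}, the Shimura variety with infinite level at $p$ is, equivariantly, the fibre product over $\Bun_H$ of an Igusa stack and the flag variety of the Hodge-Tate period map. Divide by the level at the places above $p$ other than $v$, and absorb these places into the Igusa stack. Finally identify the factor of $\Bun_H$ at $v$ with $\Bun$, so that the trivial torsor goes to $\cE_j$.
\end{proof}

We shall assume $F^+\ne\Q$, so that all the $\Sh_{j,K}$ are projective. \emph{This assumption is part of the global setting of Theorem \ref{thm:B}.} It places no restriction on $L$.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(i)]
\item The space $H^i_\dR(Y_{j,K})[\pi_j]$ is zero for $i\ne d_j$. Pullback to the tower identifies it with $\wedge^jD\ox S$ for $i=d_j$.
\item Restriction gives $H^i_\dR(\Sh_{j,K})[\pi_j]\aisom H^i_\dR(Y_{j,K})[\pi_j]^{\oplus c_j}$ for all $i$.
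\item We have $\dim H^0(\Sh_{j,K},\Omega^{d_j})[\pi_j]=c_j\dim S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\varpi$ acts with finite order on $\Sh_{j,K}$ and on $Y_{j,K}$. So for these spaces the first term of \eqref{eq:zeta} is naturally $H^{i-1}_\dR[\pi_j]$.

Take $\cT=[\cX/G]=\coprod[*/\Gamma]$, mapping to the stratum of $\cE_0$. Then $\cT_K=Y_{j,K}$ and
\[
\HH^i_j(\cT,A_j)=\bigoplus_\Gamma H^{i-d_j}(\Gamma,\wedge^jD\ox\pi^*).
\]
With \eqref{eq:zeta} and Frobenius reciprocity, this proves (i) for $i\le d_j$.

The sheaf $T_{-j}A_j$ is extended by zero from the stratum of $\cE_0$. So $\HH^i_j(\cI,A_j)$ is unchanged if $\cI$ is replaced by the preimage of this stratum. Now (ii) follows from \eqref{eq:zeta} by induction on $i$. The rest of (i) follows from Poincar\'e duality on $\Sh_{j,K}$ and the vanishing already proved, applied to $\pi^\vee$.

For (iii), write $\pi_j=\cInd_J^{G_j}\Lambda$, with $J$ open and compact modulo the centre and $\Lambda$ finite-dimensional \cite{SS08}. We may take $K$ normal in $J$ and acting trivially on $\Lambda$, so that $[\pi_j]=\Hom_J(\Lambda,-)$. The group $J$ acts on the Shimura variety through a finite group $\Delta$ of automorphisms.

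This action of $\Delta$ is free. Indeed, a fixed point gives an element of $\bH_j(F^+)$ whose image in the adjoint group is bounded at all places, hence of finite order. Since $U^v$ is neat, the element is central, and the automorphism is the identity.

If $\Lambda$ does not factor through $\Delta$, both sides of (iii) vanish. Otherwise $\Lambda^\vee$ is a flat bundle on the quotient by $\Delta$. Over the complex numbers, this quotient is a compact manifold uniformized by the symmetric domain of $U(j,n-j)$. By Riemann-Roch, twisting by a flat bundle multiplies Euler characteristics by its rank. By Hirzebruch proportionality \cite{Hir58}, the topological Euler characteristic is $\binom nj$ times $\chi(\cO)=(-1)^{d_j}\chi(\Omega^{d_j})$, as it is for the Grassmannian. By (i) and (ii), the cohomology of $\Lambda^\vee$ is concentrated in degree $d_j$ and has dimension $c_j\binom nj\dim S$. By the Hodge decomposition, $\Omega^{d_j}\ox\Lambda^\vee$ has no higher cohomology. This gives (iii).
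\end{proof}

By Proposition \ref{prop:sh}, $Y_{1,K}$ is a smooth projective variety over $L$. Put
\[
H_\fm=H^{n-1}_{\text{\'et}}(Y_{1,K,\bar L},\bar\Q_p)[\pi_1][\fm].
\]

\begin{lemma}\label{lem:kott}
Every irreducible subquotient of the $\Gal(\bar L/L)$-representation $H_\fm$ is isomorphic to $\rho_{\fm,\tilde v}$.
\end{lemma}
\begin{proof}
The group $\bH_1'$ comes from a division algebra, so \cite[Theorem 1]{Kot92} applies. It says that the virtual Galois representation in an isotypic part of the cohomology has, at almost all places, the Frobenius traces of a multiple of the representation given by the Satake parameter and the Hodge cocharacter. By Lemma \ref{lem:count}, only the middle degree contributes when the component at $v$ is $\pi_1$.

For $h_\Phi h$ this representation is $\rho_\fm|_{\Gal(\bar F/F')}\ox\chi$. Here $\chi$ is the character by which the Galois group acts on the eigenspace of the central character in $H^0(\Sh(\mathbf Z,h_\Phi))$. (That we get $\rho_\fm$ and not its conjugate is a matter of signs. They can be checked for $n=1$, where $\cE_0\hookrightarrow\cE_1$ is the Lubin-Tate torsor.) Pulling back along \eqref{eq:mult} removes $\chi$, and the classes so obtained span the cohomology of $\Sh(\bH_1,h)$. It remains to restrict to $\Gal(\bar L/L)\subset\Gal(\bar F/F')$, on which $\rho_\fm$ is irreducible.
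\end{proof}

\subsection{Hodge filtrations}
We recall what we need from Hyodo-Kato theory \cite{CN21,Tsu99}. Let $X$ be a smooth partially proper rigid space over the completed maximal unramified extension of $L$, with a Weil descent datum. Then $H^i_\dR(X_C)$ carries a continuous $C$-linear action of each $w\in W_L$, functorial in $X$. It is obtained by composing the semilinear action on Hyodo-Kato cohomology with the appropriate power of Frobenius, and extending scalars. If $X$ comes from a projective variety over $L$, the de Rham comparison isomorphism identifies this action with the one on the Weil-Deligne representation of its $p$-adic \'etale cohomology.

For the Drinfeld tower this action commutes with $G\times G_1$. So we get an action of $W_L$ on $D=N_1\ox C$. On $H^{n-1}_\dR(Y_{1,K})[\pi_1]=D\ox S$, the group $W_L$ acts through the first factor. Fontaine's recipe likewise makes $D_\sigma\ox C$ a model of $\WD(M)$.

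\begin{proposition}\label{prop:drinfeld}
\begin{enumerate}[(i)]
\item There is an isomorphism $D_\sigma\cong N_1$, unique up to a scalar, which is $W_L$-equivariant over $C$.
\item Each $S[\fm]$ has a complete flag $0=S_0\subset S_1\subset\cdots$ with the following property. Under (i), the Hodge filtration of $D\ox S$ induces on each $D\ox(S_i/S_{i-1})$ the Hodge filtration of $\rho_{\fm,\tilde v}$.
\item If the automorphic representations contributing to $S[\fm]$ have multiplicity one, then any line of $S[\fm]$ can be taken for $S_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first show that $D\cong\WD(M)\ox C$. Multiplication by functions of $|\det f|$ shows that this assertion is invariant under unramified twists. So we may assume that $\omega_\pi$ has finite order. Choose any global setting for $L$. For $U^v$ small, the Poincar\'e series of a matrix coefficient of $\pi$ is non-zero, so some $S[\fm]$ is non-zero. By Lemma \ref{lem:kott}, all constituents of the $W_L$-representation $D\ox S[\fm]$ are $\WD(M)$. As $\dim D=n$, the assertion follows.

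Thus the equivariant maps form a line in $\Hom_E(D_\sigma,N_1)\ox C$. On both $D_\sigma\ox C$ and $D$, the semilinear action of $\gamma\in W_E$ conjugates the linear action of $w$ into that of $\gamma w\gamma^{-1}$. Here we use that the Weil descent datum and the $E$-structure of the tower differ by a central element, which acts on $D$ by a scalar. So the line is stable under $W_E$, and is defined over $E$. This proves (i).

A composition series of $H_\fm$ gives a chain of $W_L$-stable subspaces of $D\ox S[\fm]$. Since $D$ is irreducible, they have the form $D\ox S_i$. Now (ii) follows from Lemma \ref{lem:kott}, the strict exactness of $D_\dR$ on de Rham representations, and Schur's lemma.

Under the hypothesis of (iii), $S[\fm]$ is a sum of pairwise non-isomorphic simple modules over the full Hecke algebra of $U^v$. The corresponding multiplicity spaces in $H_\fm$ have dimension $n$. So $H_\fm$ is a direct sum of copies of $\rho_{\fm,\tilde v}$, and the filtration on $D\ox S[\fm]$ comes from the first factor.
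\end{proof}

Combining (i) with Theorem \ref{thm:ext}, we obtain the last part of Theorem \ref{thm:A}.

\begin{corollary}\label{cor:R}
The composite
\[
R_j:\wedge^jD_\sigma\cong\wedge^jN_1\cong N_j\aisom\Ext^1_{D_\sigma(G,E)}(\pi',B_j[M])
\]
is an isomorphism. Up to a scalar it depends only on $M$, $\sigma$ and $j$.
\end{corollary}

The space $Y_{j,K}$ need not be proper. For any smooth rigid space, let $\Fil^a$ be the image in de Rham cohomology of the cohomology of $\Omega^{\ge a}$. This filtration is compatible with pullbacks and cup products. It induces filtrations on
\[
H^{d_j}_\dR(Y_{j,K})[\pi_j]=\wedge^jD\ox S\qquad\text{and}\qquad H^{n-1}_\dR(Y_{1,K'})[\pi_1^\vee]=D^*\ox\check S,
\]
where we used \eqref{eq:dual}. Contraction and the duality of $S$ with $\check S$ give a pairing $\langle\,,\rangle$ between these two spaces, with values in $\wedge^{j-1}D$.

\begin{proposition}\label{prop:orth}
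If $\alpha\in\Fil^a(\wedge^jD\ox S)$, $\beta\in\Fil^b(D^*\ox\check S)$ and $a+b\ge d_j+j$, then $\langle\alpha,\beta\rangle=0$.
\end{proposition}
\begin{proof}
We use the notation of Section \ref{sec:inc}, with $B'=\check A_1$ or $B'=P_{K'}$. If $\cE''$ is semistable of degree $1$, then $\cE$ is semistable of degree $0$. So $\cF$ is extended by zero from the open substack of $\cY$ where $\cE$ lies in $[*/G]$. We may therefore replace $\cY$ and $\cZ$ by their parts over $[*/G]$.

The map $\cT=[\cX/G]\to[*/G]$ is proper, and the direct image of $\one$ is $C^\infty(\cX,C)$. Integration over $\cX$ and proper base change give averaging maps
\[
\Hom_{\cD(\cY\times_{[*/G]}\cT)}(\cF,\one[\delta])\to\Hom_{\cD(\cY)}(\cF,\one[\delta]),
\]
and similarly for $\cZ$. They are functorial in $\cF$ and commute with $z^*$.

View $\alpha$ in $\HH^{d_j}_j(\cT,A_j)$ and $\beta$ in $\HH_1^{d_1}(\cT,\check A_1)$. Let $\kappa$ be the average of their external product. By \eqref{eq:H}, $\alpha$ and $\beta$ are $G$-maps from $T_{-j}A_j$ and $T_{-1}\check A_1$ to $C^\infty(\cX,C)$. Under \eqref{eq:two}, $\kappa$ is the integral of their product. So $\kappa\in\wedge^jD\ox D^*$ is obtained by pairing $S$ with $\check S$, and its contraction is $\pm\langle\alpha,\beta\rangle$.

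By Proposition \ref{prop:inc}, it remains to show that $z^*\kappa_P=0$. By \eqref{eq:dR}, this class is the average of a class in $H^\delta_\dR(Z)$, where
\[
Z=\coprod_\Gamma\Gamma\backslash\{(x,y)\in\cM_{j,K}\times\cM_{1,K'}:\cE''_y\subset\cE'_x\}.
\]
That class is the cup product of the pullbacks of a class in $\Fil^aH^{d_j}_\dR(Y_{j,K})$ and a class in $\Fil^bH^{n-1}_\dR(Y_{1,K'})$. It therefore lies in $\Fil^{a+b}$. But $Z$ is locally \'etale over the variety of pairs consisting of a $j$-plane and a line in it. So $Z$ is smooth of dimension $d_j+j-1<a+b$, and $\Fil^{a+b}H^\delta_\dR(Z)=0$.
\end{proof}

For $\xi\in\wedge^{j-1}D^*$ and $\alpha\in\wedge^jD\ox S$, write $\xi\lrcorner\alpha\in D\ox S$ for the contraction. Define
\[
Q=\{\alpha\in\wedge^jD\ox S:\ \xi\lrcorner\alpha\in\Fil^{n-j}(D\ox S)\text{ for all }\xi\in\wedge^{j-1}D^*\}.
\]

\begin{corollary}\label{cor:Q}
We have $\Fil^{d_j}(\wedge^jD\ox S)\subset Q$.
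\end{corollary}
\begin{proof}
Proposition \ref{prop:orth} for the first tower shows that $\Fil^{n-j}(D\ox S)$ and $\Fil^j(D^*\ox\check S)$ are orthogonal for a perfect pairing. By Poincar\'e duality on the projective variety $Y_{1,K'}$, their dimensions add up to $n\dim S$. So each is the annihilator of the other.

Now let $\alpha\in\Fil^{d_j}(\wedge^jD\ox S)$. Proposition \ref{prop:orth} with $(a,b)=(d_j,j)$ shows that every $\xi\lrcorner\alpha$ annihilates $\Fil^j(D^*\ox\check S)$.
\end{proof}

\subsection{Local-global compatibility}
For a line $\ell\subset\wedge^jD_\sigma=N_j$, let $W_\ell\subset\Omega_j^{d_j}[M]$ be the preimage of $\ell\ox\pi'$. Its extension class spans $R_j(\ell)$, and $\Pi^j(\ell)=W_\ell'$. We fix a generator $e_\ell$ of $\ell$, which determines the inclusion $\pi\subset\Pi^j(\ell)$.

\begin{theorem}\label{thm:lgc}
In the setting of Section \ref{sec:global}, let $\fm$ be an eigensystem occurring in $S$, with $\rho_\fm$ defined over $E$. The map
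\[
\Hom_G(\Pi^j(\ell),\widehat S[\fm])\to\Hom_G(\pi,\widehat S[\fm])
\]
is non-zero if and only if $\ell=\ell_j(\rho_{\fm,\tilde v})$. In that case it is surjective if the automorphic representations contributing to $S[\fm]$ have multiplicity one.
\end{theorem}
\begin{proof}
\emph{Reduction to differential forms.} The space $W_\ell$ is reflexive, so Frobenius reciprocity gives
\[
\Hom_G(\Pi^j(\ell),\widehat S)=\bigoplus_\Gamma W_\ell^\Gamma .
\]
This is the space of $E$-rational forms $\eta\in H^0(Y_{j,K},\Omega^{d_j})[\pi_j]$ whose de Rham class has the shape $e_\ell\ox\phi$ with $\phi\in S$. The identification is $\mathbb T$-equivariant, and the restriction of $\eta$ to $\pi$ is $\phi$. So we must decide for which $\phi\in S[\fm]$ the class $e_\ell\ox\phi$ is represented by a holomorphic eigenform.

\emph{The upper bound.} For every eigensystem $\fm$ in $S$, write $\ell_\fm\subset\wedge^jD$ for the $C$-line given by $\ell_j(\rho_{\fm,\tilde v})$. The space $Q$ is $\mathbb T$-stable, so $Q=\bigoplus Q[\fm]$. Take a flag $(S_i)$ of $S[\fm]$ as in Proposition \ref{prop:drinfeld}.

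Let $\alpha\in Q\cap(\wedge^jD\ox S_i)$, and let $\bar\alpha$ be its image in $\wedge^jD\ox(S_i/S_{i-1})\cong\wedge^jD$. All contractions $\xi\lrcorner\bar\alpha$ lie in the $j$-dimensional space $\Fil^{n-j}D$ attached to $\rho_{\fm,\tilde v}$. The span of these contractions is the smallest subspace $U\subset D$ with $\bar\alpha\in\wedge^jU$. Hence
\begin{align}\label{eq:line}
\bar\alpha\in\ell_\fm .
\end{align}
In particular $\dim Q[\fm]\le\dim S[\fm]$, and equality implies $\ell_\fm\ox S_1\subset Q$.

Suppose now that $\eta$ restricts to some $\phi\ne0$ in $S[\fm]$. Then $e_\ell\ox\phi\in Q$ by Corollary \ref{cor:Q}. Apply \eqref{eq:line} with $i$ minimal such that $\phi\in S_i$. We get $e_\ell\in\ell_\fm$, which proves the ``only if'' part.

\emph{The lower bound.} As $\Sh_{j,K}$ is projective, its holomorphic top forms inject into its de Rham cohomology. By Lemma \ref{lem:count}(ii) and Corollary \ref{cor:Q}, restriction to the basic locus then gives a $\mathbb T$-equivariant injection
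\[
H^0(\Sh_{j,K},\Omega^{d_j})[\pi_j]\hookrightarrow Q^{\oplus c_j}.
\]
The source has dimension $c_j\dim S$ by Lemma \ref{lem:count}(iii), and $\dim Q\le\dim S$. So this map is bijective, and $\dim Q[\fm]=\dim S[\fm]$ for all $\fm$. It follows that $\ell_\fm\ox S_1\subset Q[\fm]$, and that every element of $Q[\fm]$ is the class of a holomorphic $\fm$-eigenform on $Y_{j,K}$ over $C$.

Let $\ell=\ell_j(\rho_{\fm,\tilde v})$ and $0\ne\phi\in S_1$. We have found an eigenform over $C$ with class $e_\ell\ox\phi$. Forms over $C$ are the completed tensor product of forms over $E$ with $C$. Applying a continuous $E$-linear map $\lambda:C\to E$ gives an eigenform over $E$ with class $e_\ell\ox\lambda(\phi)$, and this is non-zero for suitable $\lambda$. So the restriction map is non-zero.

Under multiplicity one, Proposition \ref{prop:drinfeld}(iii) allows us to take for $\phi$ any non-zero element of $\Hom_G(\pi,\widehat S[\fm])$. Choosing $\lambda$ with $\lambda(1)=1$ proves surjectivity.
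\end{proof}

\begin{remark}\label{rem:image}
Let $\Pi^j(\ell)\to\widehat S[\fm]$ be a map which is non-zero on $\pi$. Its coimage is a non-split extension of a non-zero quotient of $\Pi^j$ by $\pi$, since a retraction onto $\pi$ would split $\Pi^j(\ell)$. Breuil's conjecture leads one to expect that this quotient is all of $\Pi^j$. We have not proved this.
\end{remark}

\end{document}
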